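\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\pow}{\mathrm{powers}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Hofer's distance to autonomous maps]{Hofer's distance to autonomous maps on K\"ahler manifolds, fibrations and plumbings}
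\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polterovich and Shelukhin conjectured that every closed symplectic manifold carries Hamiltonian diffeomorphisms arbitrarily far, in Hofer's metric, from the autonomous ones. We prove this for all closed K\"ahler manifolds with $b_1>0$, and whenever two closed two-sided hypersurfaces meet transversally along a connected symplectic submanifold. In these cases we also embed a free group of rank two in every asymptotic cone of the Hamiltonian group. A parallel argument for Lagrangians proves the conjecture for the quartic K3 surface. Finally, the distance to $k$-th powers is unbounded, for each $k\ge2$, on every symplectic fibration over a surface of genus at least two that is a product or has fibres of non-zero Euler characteristic.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and main results}
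Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n$, either closed or a Liouville domain. A Hamiltonian $H:S^1\times M\to\R$ generates an isotopy by the rule $\omega(X_H,\cdot)=-dH$, with time-one map $\phi_H$. The time-one maps of Hamiltonians supported in the interior of $M$ form the group $\Ham(M)$. Hofer's bi-invariant distance $d_H(\phi,\psi)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over those $H$ with $\phi_H=\phi\psi^{-1}$.

Write $\Aut(M)$ for the set of maps generated by time-independent Hamiltonians, and $\Ham^k(M)\supset\Aut(M)$ for the set of $k$-th powers. Put
\[
\aut(M)=\sup_\phi d_H(\phi,\Aut(M)),\qquad \pow_k(M)=\sup_\phi d_H(\phi,\Ham^k(M)).
\]
Polterovich and Shelukhin \cite{PS} conjectured that $\aut(M)=\infty$ for every closed $M$; this is Problem 22 in \cite{MS}. For surfaces the conjecture is now a theorem. It was proved in \cite{PS} in genus at least four, by Chor \cite{Ch} in genus two and three, by Khanevsky \cite{Kh} for the torus, and recently in \cite{PS2} for the sphere.

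The higher-dimensional examples known to us are of two kinds. The first are products $\Sigma\times N$ with a surface of higher genus. There $\pow_k=\infty$ for all $k\ge2$ if $N$ is symplectically aspherical \cite{PS}, and under restrictions on $k$ for other $N$ \cite{Zh,PSS}. The second are the manifolds satisfying Wang's condition (*) \cite{Wa}. These are symplectically aspherical manifolds or Weinstein domains with two Lagrangian tori that cross once and generate a subgroup $\Z^n*\Z^n$ of $\pi_1(M)$, subject to an atoroidality assumption. For them Wang obtains $\pow_k=\infty$ and a free subgroup of the asymptotic cone. In both cases periodic orbits are told apart by their free homotopy classes, so a large fundamental group is needed.

Our main argument uses contractible orbits, and tells them apart by a Mayer--Vietoris sequence. It applies under the first two conditions below.

\begin{defi}\label{cond}
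We consider three conditions on $(M,\omega)$.
\begin{itemize}
\item[(H)] $M$ is closed, and there is a smooth map $(x,y):M\to\R^2/\Z^2$ such that $Z=\{x=y=0\}$ is non-empty and the Poisson bracket $\{x,y\}=dy(X_x)$ is positive along $Z$.
\item[(L)] $M$ contains closed connected spin Lagrangians $L_1,L_2$ that meet transversally at exactly one point, and either
\begin{itemize}
\item[(a)] $\omega$ vanishes on $\pi_2(M,L_1\cup L_2)$, or
\item[(b)] $M$ is a closed $4$-manifold with $c_1=0$, and $L_1,L_2$ are spheres.
\end{itemize}
\item[(F)] $M$ is closed, and there are a smooth map $\pi:M\to\Sigma$ to a closed oriented surface of genus at least two and simple closed curves $a,b\subset\Sigma$ crossing once, such that every point of $a\cup b$ is a regular value whose fibre $Z$ is a connected symplectic submanifold.
\end{itemize}
\end{defi}

Conditions (H) and (F) involve no asphericity, monotonicity or rationality assumption. Section \ref{examples} verifies the following examples.

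(1) Condition (H) holds for closed K\"ahler manifolds with $b_1>0$, for all linear symplectic tori, and for symplectic or Lefschetz fibrations over surfaces of positive genus.

(2) Condition (L) holds for every manifold satisfying (*), for the Milnor fibres $A_k$ with $k\ge2$, and for the quartic K3 surface.

(3) Condition (F) holds, with $\chi(Z)\ne0$, for all symplectic surface bundles with base and fibre of genus at least two, and for all closed examples constructed in \cite[Section 2]{Wa}.

\begin{thm}\label{main}
Let $M$ satisfy (H) or (L). For every $D>0$ there are $f\in\Ham(M)$ and $l\ge1$ with $d_H(f,\Ham^{2^l}(M))\ge D$. In particular, $\aut(M)=\infty$.
\end{thm}

\begin{cor}
The Polterovich--Shelukhin conjecture holds for every closed K\"ahler manifold with $b_1>0$, and for the quartic K3 surface.
\end{cor}

In Theorem \ref{main} the order of the root depends on $D$. Over a base of genus at least two, we can prescribe it.

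\begin{thm}\label{fixedk}
Suppose that $M$ satisfies (F) with $\chi(Z)\neq0$, or that $M=\Sigma\times N$, where $\Sigma$ is a closed surface of genus at least two and $N$ is any closed symplectic manifold. Then $\pow_k(M)=\infty$ for every $k\ge2$.
\end{thm}

This removes the conditions on the monodromy from the examples of \cite{Wa}, and the restrictions on $k$ from \cite{Zh,PSS}.

Next fix a non-principal ultrafilter $\mathcal U$. The asymptotic cone $\mathrm{Cone}_{\mathcal U}(\Ham(M))$ is the group of sequences $(f_N)$ with $d_H(f_N,\mathrm{id})=O(N)$, with the distance $\lim_{\mathcal U}d_H(f_N,g_N)/N$, where sequences at distance zero are identified. Free subgroups of such cones were found in \cite{AG,Ch,Wa}; for the sphere see \cite{PS2}.

\begin{thm}\label{cone}
If $M$ satisfies (H), there is an injective homomorphism $\mathbb F_2\to\mathrm{Cone}_{\mathcal U}(\Ham(M))$. It sends each element that is not conjugate to a power of a generator to a point at distance at least $1/5$ from every sequence of autonomous maps.
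\end{thm}

Part of the proof needs only one circle-valued function. It gives a case of the conjecture that Hofer's diameter is always infinite; see \cite{JK} for a recent account of that problem.

\begin{prop}\label{diam}
If $M$ is closed and $b_1(M)>0$, then $\Ham(M)$ contains a one-parameter subgroup isometric to $\R$.
\end{prop}

\begin{rmk}
We do not prove the Polterovich--Shelukhin conjecture in full. It would imply the diameter conjecture, which is open. Nor do we prove $\pow_k=\infty$ for a fixed $k$ under (H) or (L) alone. So we recover Wang's statement on autonomous maps for all manifolds satisfying (*), but the statement for fixed $k$ only in the setting of Theorem \ref{fixedk}.
\end{rmk}

\subsection{Organization and outline of the proof}
Our maps are compositions of two strong twists, like the eggbeaters of \cite{PS} and the linked twist maps of \cite{Wa}. The obstruction to roots also comes from \cite{PS}: loop rotation acts non-trivially on a long-lived Floer class of an iterate. For Theorems \ref{main} and \ref{cone} we find such a class without enumerating periodic orbits, in three steps.
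\begin{itemize}
\item To a cyclic list of subsets of $M$, called an itinerary, we attach a direct limit of Floer groups. This adapts Varolgunes' relative symplectic cohomology \cite{Va} to several subsets visited in turn.
\item Mayer--Vietoris sequences reduce the non-vanishing of this limit to the non-vanishing of an intersection product.
\item A class attached to an asymmetric itinerary lifts to the Floer homology of the square of a linked twist map, where rotation moves it.
\end{itemize}

Section \ref{examples} treats the examples and Section \ref{prelim} the Floer theory. Section \ref{itin} introduces itineraries and deduces Theorems \ref{main} and \ref{cone} from two non-vanishing statements. These are proved in Sections \ref{hyp} and \ref{lag}. Section \ref{roots} proves Theorem \ref{fixedk}.

\section{Constructions of examples}\label{examples}

\subsection{Hypersurfaces and fibrations}
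A closed two-sided hypersurface is the zero set of a map to $\R/\Z$ that runs once around the circle across a collar and equals $1/2$ elsewhere. Two transverse hypersurfaces thus give a map $(x,y)$ to the torus. The bracket $\{x,y\}$ is non-zero exactly at those points of their intersection $Z$ where $Z$ is symplectic. If $Z$ is connected and symplectic, (H) holds after changing the sign of $y$ if necessary.

This applies to any map to a surface of positive genus that has a connected symplectic regular fibre: take the preimages of two generic curves that cross only at the corresponding point. On a linear torus, two of the coordinates have a non-zero constant bracket, so (H) holds there too.

Condition (F) is immediate for symplectic and Lefschetz fibrations with connected fibres over a surface of genus at least two. It survives a symplectic sum along a fibre lying over a small disc disjoint from $a\cup b$, since the map to the disc extends over the new piece. The Luttinger surgeries of \cite{Wa} take place over an extra handle of the base. Collapsing that handle gives the required map.

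\subsection{K\"ahler manifolds}
\begin{prop}
A closed K\"ahler manifold with $b_1>0$ satisfies (H).
\end{prop}

\begin{proof}
Take a non-zero holomorphic $1$-form $\Omega=\theta_1+i\theta_2$. It is closed, $|\theta_1|=|\theta_2|$, and the bracket of $\theta_1$ and $\theta_2$ is $|\theta_1|^2$ up to a fixed sign. By Dirichlet's approximation theorem, for each $\epsilon>0$ there are an integer $Q\ge1$ and closed forms $\theta_i'$ with integral periods such that $|\theta_i'-Q\theta_i|\le\epsilon$ everywhere. Integrating them gives $\ell:M\to\R^2/\Z^2$. For small $\epsilon$ we have $\int\theta_1'\wedge\theta_2'\wedge\omega^{n-1}\neq0$, so $\ell$ is onto. The bracket of $\theta_1'$ and $\theta_2'$ is non-zero, with the original sign, outside $B=\{Q|\theta_1|\le3\epsilon\}$. It remains to find a fibre of $\ell$ that misses $B$.

Near a zero $z$ of $\Omega$, write $\Omega=dh$ with $h(z)=0$. By the \L ojasiewicz gradient inequality, $|h|\le|\theta_1|$ on a small ball about $z$. Cover the zero set by finitely many such balls, independently of $\epsilon$. They cover $B$ when $\epsilon$ is small. On each ball $\ell=\ell(z)+Qh+O(\epsilon)$, and $|Qh|\le3\epsilon$ at points of $B$. Thus $\ell(B)$ lies in a fixed number of discs of radius $O(\epsilon)$. For small $\epsilon$ these do not cover the torus.
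\end{proof}

\subsection{Pairs of Lagrangians}
Under (*), the map $\pi_1(T_1\cup T_2)\to\pi_1(M)$ is injective, where $T_1,T_2$ are the two tori. Hence $\pi_2(M)\to\pi_2(M,T_1\cup T_2)$ is onto, and (L)(a) follows. Condition (L)(a) also holds for two exact spin Lagrangians crossing once in a Liouville domain. This covers the Milnor fibres $A_k$ with $k\ge2$. A smooth quartic in $\mathbb{CP}^3$ degenerates to one with an $A_2$ singularity, and the two vanishing spheres give (L)(b).

\section{Preliminaries}\label{prelim}

\subsection{Filtered Floer homology}
Let $X$ be a closed connected symplectic manifold. We use Floer theory over $\Q$, defined by virtual counts \cite{Pa,Va,FOOO}. Empty moduli spaces count as zero, and regular ones are counted classically. Until Section \ref{roots}, an \emph{orbit} is a contractible one-periodic orbit.

The action of a capped orbit is $\int H_t\,dt-\int\omega$. Let $\Gamma\subset\R$ be the group of periods and $\Lambda$ the Novikov field with exponents in $\Gamma$, where $T^g$ lowers action by $g$. Let $\Lambda_0\subset\Lambda$ be the valuation ring. If $H$ is non-degenerate with $\nu$ orbits, then $\CF(H)\cong\Lambda^\nu$. For a window $W=[a,b)$, let $\HF^W(H)$ be the homology of $\CF^{<b}/\CF^{<a}$. It is a $\Lambda_0$-subquotient of $\Lambda^\nu$. Since $\Lambda_0$ is a valuation ring, every finitely generated submodule of such a subquotient is generated by $\nu$ elements.

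For degenerate $H$, take the direct limit over non-degenerate $H'>H$. Raising the endpoints of $W$ induces maps of these groups. We write $\iota_d:\HF^W\to\HF^{W+d}$ for the shift, which vanishes if $d\ge b-a$. We use the following properties.

\smallskip
\textbf{(P1) Continuation.} For $H\ge K$ there are functorial maps $\HF^W(H)\to\HF^W(K)$. If $H-K$ is a function of time with integral $d$, then $\HF^W(K)=\HF^{W+d}(H)$ and this map is $\iota_d$.

\textbf{(P2) Spectral invariants.} The group $\HF^W(0)$ is the part of $H_*(X;\Lambda)$ with action in $W$. If $H\le0$ and a class $\alpha$ of action less than $b$ maps to zero in $\HF^{[a,b)}(H)$, then its spectral invariant satisfies $c(\alpha;H)\le a$. Spectral invariants are monotone in $H$, homotopy invariant for normalized Hamiltonians, and satisfy
\[
c(\alpha*\beta;H\#K)\le c(\alpha;H)+c(\beta;K).
\]
For $H\le 0$ and $b>0$ we denote the image of the unit $[X]$ in $\HF^{[a,b)}(H)$ by $e$.

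\textbf{(P3) Mayer--Vietoris.} Suppose that $\{H>K\}$ and $\{H<K\}$ have disjoint closures in $S^1\times X$. Suppose also that no orbit of $H$, $K$, $\max(H,K)$ or $\min(H,K)$ has a graph meeting both closures. Then there is a long exact sequence
\begin{multline*}
\cdots\xrightarrow{\ \partial\ }\HF^W(\max(H,K))\to\HF^W(H)\oplus\HF^W(K)\\
\to\HF^W(\min(H,K))\xrightarrow{\ \partial\ }\cdots,
\end{multline*}
natural under continuation and change of window. Indeed, for non-degenerate Hamiltonians \cite[Proposition 4.1.1]{Va} states that the square of the four complexes is acyclic over the Novikov ring, hence below every action level. Naturality comes from the three-dimensional cubes of \cite[Section 3]{Va}. In the degenerate case, add the same small generic positive function to all four Hamiltonians and pass to the limit. The hypothesis persists by compactness.

\textbf{(P4) Small Hamiltonians.} Multiply finitely many Morse functions, and generic homotopies between them, by a sufficiently small $\eta>0$. Then the trajectories that lower action by less than $\eta$ are regular and independent of $t$ \cite{SZ,HS}. So in windows of length $\eta$ the trivially capped critical points span a direct summand, on which (P3) is the Mayer--Vietoris sequence of sublevel sets.

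\textbf{(P5) Rotation and invariance.} Rotation of loops identifies $\HF^W(H(t,\cdot))$ with $\HF^W(H(t+\theta,\cdot))$, compatibly with continuation. In particular, rotation by $1/p$ gives an operator $R$, with $R^p=1$, on the groups of $H^{(p)}(t,\cdot)=pH(pt,\cdot)$. Up to a common translation of the windows, the groups $\HF^W(H^{(p)})$ with the maps $R$ and $\iota_d$ depend only on $\phi_H$; see \cite{PS,Zh,Us}.

\smallskip
On a Liouville domain we use Hamiltonians that depend only on $t$ near the boundary, perturbed to have a small negative slope there; see \cite{FS}. Then $H_*(X)$ is replaced by $H_*(X,\partial X)$. The maximum principle confines all trajectories, and the properties above hold with the same proofs.

\subsection{Slow homotopies}
Let $H_s$, $s\in[0,1]$, be a piecewise smooth path of Hamiltonians. The \emph{drift} of an orbit $z$ of $H_s$ is $\int_0^1\partial_sH_s(t,z(t))\,dt$. The next lemma is a form of the usual adiabatic argument.

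\begin{lem}\label{slow}
Let $W=[a,b)$.
\begin{enumerate}
\item If all drifts are less than $\kappa>0$, the path defines a map $\HF^W(H_0)\to\HF^{W+\kappa}(H_1)$. This map is invariant under deformation through such paths with fixed ends. If the path is non-increasing on $[0,s_0]$, the map factors through continuation to $\HF^W(H_{s_0})$. If $s_0=1$, it is continuation followed by $\iota_\kappa$.
\item If the path is non-increasing and all drifts are at most $-\eta$, where $\eta>b-a$, then the continuation map $\HF^W(H_0)\to\HF^W(H_1)$ vanishes.
\item If $\Gamma=0$, it suffices in (2) to bound the drift of orbits of action at most $b$.
\item If $c_1=0$, then for vanishing in degree $k$ it suffices in (2) to bound the drift of those orbits that are limits of non-degenerate orbits of degree $k$ of perturbations of $H_s$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that all drifts are less than $\kappa\in\R$. For a contractible loop $z$ put $\mathcal E_s(z)=\int|\dot z-X_{H_s}|^2dt$. By Arzel\`a--Ascoli, there is $\mathcal E>0$ such that $\mathcal E_s(z)<\mathcal E$ implies $\int\partial_sH_s(t,z)\,dt<\kappa$. We can choose $\mathcal E$ so that this remains true when a small function $P$, making both ends non-degenerate, is added to every $H_s$.

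Traverse the path as $s=s(\tau)$ with $0\le s'\cdot(\max|\partial_sH_s|+|\kappa|)\le\mathcal E$. Along a continuation trajectory $u$ the action satisfies
\[
\frac{d}{d\tau}\mathcal A_{H_{s(\tau)}}(u_\tau)=-\mathcal E_{s(\tau)}(u_\tau)+s'(\tau)\int_0^1\partial_sH_s(t,u_\tau)\,dt\le\kappa s'(\tau).
\]
So it increases by at most $\kappa$, and breaking or bubbling only lowers it. The estimate is uniform over compact families of paths, so it holds for the chain homotopies too. Letting $P\to0$ gives (1). Taking $-\eta<\kappa<a-b$ gives (2). For (3), note that along a non-increasing path all loops $u_\tau$ have action less than $b$. Only orbits of action at most $b$ then occur in the compactness argument.

For (4), fix $b-a<\eta'<\eta$. Choose $P$ small and generic. Then the parameters $s$ for which $H_s+P$ is degenerate form a closed null set, and all non-degenerate orbits of degree $k$ have drift less than $-\eta'$. On a compact interval of non-degenerate parameters, Gromov compactness gives $\hbar>0$ with the following property. For small $h$, a continuation trajectory from $s$ to $s+h$ either has energy at least $\hbar$ or stays close to its initial orbit. Each short step therefore lowers action in degree $k$ by at least $\eta'h$. Compose these steps over finitely many intervals of total length close to $1$. The remaining steps do not raise action.
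\end{proof}

\subsection{Loop rotation and distance to powers}
The following is a variant of the root obstructions of \cite{PS,Zh}. It requires only an upper bound on multiplicities.

\begin{lem}\label{spread}
Let $p$ be prime and $\epsilon\ge0$. Suppose that $\iota_d(R-1)\neq0$ on $\HF^W(H^{(p)})$ for some $W$. Suppose also that for every $W$ the image of $\iota_\epsilon$ on this group is a subquotient of $\Lambda^\nu$. If $p^l>\nu$, then
\[
d_H(\phi_H,\Ham^{p^l}(X))\ge\frac{d-\epsilon}{2p}.
\]
\end{lem}

For $\epsilon>0$ such a $\nu$ always exists, because $\iota_\epsilon$ factors through the homology of a non-degenerate Hamiltonian.

\begin{proof}
Suppose that $d_H(\phi_H,\psi^{p^l})<\sigma$. Generate $\psi^{p^l}$ by a Hamiltonian $K$ of period $p^{-l}$. By (P5) we may change the Hamiltonian generating $\phi_H$. After reparametrizing a short isotopy and adding a function of time, we may thus assume $K\le H\le K+\sigma$. Then $\iota_{p\sigma+\epsilon}$ for $K^{(p)}$ factors through $\iota_\epsilon$ for $H^{(p)}$, so its image is a subquotient of $\Lambda^\nu$.

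Rotation by $p^{-l-1}$ gives an operator $S$ on the groups of $K^{(p)}$, with $S^{p^l}=R$. Any class $z=\iota_{p\sigma+\epsilon}(R-1)v$ is killed by $1+R+\dots+R^{p-1}$. As a polynomial in $S$, this is irreducible over $\Q$, of degree $p^l(p-1)>\nu$. Consider the $\Lambda_0$-span of the classes $S^iz$. Its reduction modulo the maximal ideal is a vector space over the corresponding cyclotomic field, and has dimension at most $\nu$ over $\Q$. It is therefore zero, and $z=0$ by Nakayama's lemma. Continuing back, we get $\iota_{2p\sigma+\epsilon}(R-1)=0$ for $H^{(p)}$. Hence $2p\sigma+\epsilon>d$.
\end{proof}

\begin{lem}\label{descend}
If $\pow_{p^l}(M)=\infty$ for some $l\ge1$, then $\pow_p(M)=\infty$.
\end{lem}

\begin{proof}
Bi-invariance gives $d_H(\phi^k,\psi^k)\le k\,d_H(\phi,\psi)$. Taking approximate $p$-th roots $l$ times, we obtain $\pow_{p^l}\le(1+p+\dots+p^{l-1})\,\pow_p$.
\end{proof}

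\section{Linked twist maps and their itineraries}\label{itin}

We treat (H) and (L) together, using a sequence of manifolds $X_m$ with two \emph{coordinates} $x,y:X_m\to Y$.

In case (H), fix $0<r<1/4$ and $b_0>0$ such that $\{x,y\}\ge b_0$ wherever $|x|,|y|\le r$. Put $Y=\R/m\Z$. Pull the covering $Y^2\to\R^2/\Z^2$ back to $M$, and let $X_m$ be a component that meets the fibre over $(0,0)\in Y^2$. Orbits of Hamiltonian loops on a closed manifold are contractible. Hence lifting isotopies defines a homomorphism $\Ham(M)\to\Ham(X_m)$, which does not increase $d_H$.

In case (L), put $X_m=M$ and $Y=[0,\infty)$. Identify a neighbourhood of $L_1\cup L_2$ with a plumbing of cotangent disc bundles. The two bundles overlap in a Darboux chart $(q,p)$ with $L_1=\{p=0\}$ and $L_2=\{q=0\}$. Choose metrics on $L_1,L_2$ that are Euclidean in this chart. In case (b), choose them with non-negative curvature, as on a convex surface with a flat piece. Let $x$ and $y$ be the fibre norms in the two bundles, extended by a constant outside them.

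Fix $\varrho\ge0$ with compact support in $(0,1)$ and integral $1$. The \emph{word} with \emph{letters} $F_1,\dots,F_k\in C^\infty(X_m)$ is the Hamiltonian
\[
\langle F_1,\dots,F_k\rangle=\sum_{i=1}^kk\varrho(kt-i+1)F_i .
\]
It runs the flows of the letters in consecutive time \emph{slots}, with pauses between them. Passing to $H^{(2)}$ repeats the word, and rotation permutes the letters cyclically. If a letter is a function of one coordinate, that coordinate is constant along trajectories during its slot.

A \emph{gate} is a condition $x\in I$ or $y\in I$, where $I\subset Y$ is a finite union of closed intervals. We allow $I=\varnothing$ and $I=Y$. The set $I$ may depend on $m$, provided that its gaps have lengths bounded below. An \emph{itinerary} is a list $\bI=(I_1,\dots,I_k)$ of gates.

Fix a smooth non-decreasing function $\vartheta$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For a gate $x\in I$ and large $j$, put $g^j_I=-\vartheta(j\,\dist(x,I))$, and likewise for $y$. Set
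\[
H_{j,N}(\bI)=\langle Ng^j_{I_1},\dots,Ng^j_{I_k}\rangle .
\]
These Hamiltonians are non-increasing in $j$ and in $N$. We define
\[
V^W(\bI)=\varinjlim_j\Big(\prod_m\HF^W(H_{j,j}(\bI);X_m)\Big/\bigoplus_m\HF^W(H_{j,j}(\bI);X_m)\Big).
\]
Thus a class is a sequence indexed by $m$, given at some \emph{stage} $j$. It vanishes if, at some later stage, its terms vanish for all large $m$. This construction preserves exact sequences.

Call an orbit \emph{trapped} if, in every slot, the relevant coordinate is at distance less than $2/j$ from the gate.

\begin{lem}\label{basic}
\begin{enumerate}
\item Let $I,I'$ be gates for the same coordinate, with $\dist(I\setminus I',I'\setminus I)$ bounded below by a positive constant. Keeping the other gates fixed, we have a long exact sequence
\[
\cdots\xrightarrow{\partial}V^W(I\cup I')\to V^W(I)\oplus V^W(I')\to V^W(I\cap I')\xrightarrow{\partial}\cdots .
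\]
\item Let $E$ be a word whose $i$-th letter is a function of the coordinate of $I_i$, with $|E|\le C$. Suppose that for every large $j$ and every $N_1$, the Hamiltonians $H_{j,N}(\bI)+E$ with $j\le N\le N_1$ have no trapped orbits once $m$ is large. Then $\iota_{2C}=0$ on every $V^W(\bI)$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $j$ we have $\max(g^j_I,g^j_{I'})=g^j_{I\cup I'}$ and $\min(g^j_I,g^j_{I'})=g^j_{I\cap I'}$. The two strict inequalities hold on separated ranges of a coordinate that is conserved during the slot. So (P3) gives (1).

An orbit that is not trapped has drift at most $-1$ with respect to $N$. By Lemma \ref{slow}(2), continuation from $H_{j,j}+E-C$ to $H_{j,N_1}+E-C$ vanishes once $N_1-j$ exceeds the length of $W$. Continuation from $H_{j,j}$ to $H_{N_1,N_1}-2C$ factors through this map, which proves (2).
\end{proof}

In particular, $V^W(\bI)=0$ if one of the gates is empty.

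\begin{defi}
An itinerary $\bI$ is \emph{essential}, with constant $C>0$, if $V^{[-N,C)}(\bI)\to V^{[-C,N)}(\bI)$ is non-zero for every $N>C$.
\end{defi}

Let $\varphi:V^W(\bI)\to V^W(\bI')$ be maps that commute with changes of window, and let $C'$ be independent of $W$. Increasing the constant by $C'$ gives two rules:
\begin{itemize}
\item[(E1)] if $\bI'$ is essential and $\operatorname{im}\iota_{C'}\subset\operatorname{im}\varphi$, then $\bI$ is essential;
\item[(E2)] if $\bI$ is essential and $\iota_{C'}(\ker\varphi)=0$, then $\bI'$ is essential.
\end{itemize}

From now on the gates of an itinerary alternate between $x$ and $y$, starting with $x$. The following two statements are proved in Sections \ref{hyp} and \ref{lag}.

\begin{prop}\label{essH}
In case (H), every itinerary consisting of an even number of closed intervals in $J=[-r/4,r/4]$ is essential.
\end{prop}

\begin{prop}\label{essL}
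In case (L), put $A=[0,\delta]$ and $P=[2\delta,3\delta]$. For small $\delta>0$ the itinerary $(A,A,P,A)$ is essential.
\end{prop}

\subsection{From itineraries to Hofer's distance}

\begin{prop}\label{split}
Let $\bI=(I_1,\dots,I_{2k})$, with $k$ even and indices modulo $2k$, be essential with constant $C$. Suppose that $I_i$ and $I_{i+k}$ are either equal or at distance at least $\delta>0$, and that the second case occurs. Given $N>2C$ and $B$, the following holds for all large $j$.

Let $\Phi_i=\Phi_{i+k}\ge-B$ be functions on $M$ of the coordinate of $I_i$. Suppose that their lifts equal $N_ig^j_{I_i}$ on the $\delta$-neighbourhood of $I_i$, with $N_i\ge N$. Then, for some $l$, the time-one map of $H=\langle\Phi_1,\dots,\Phi_k\rangle$ is at distance at least $(N-2C)/5$ from $\Ham^{2^l}(M)$.
\end{prop}

\begin{proof}
Put $W=[C-N,C)$ and $d=N-2C$. Choose $v\in V^W(\bI)$ with $\iota_dv\ne0$. Represent it at a stage $j_0>\max(B,4/\delta)$, with letters $f_i=j_0g^{j_0}_{I_i}$, and let $j\ge4j_0$. Write $d_i$ for the distance from the coordinate to $I_i$. On each $X_m$ define
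\[
K_i=f_i+N_ig^j_{I_i},\qquad
K_i'=\begin{cases}-N_i&\text{where }d_i\le\delta,\\ \Phi_i&\text{where }d_i\ge2/j.\end{cases}
\]
Then $\max(K_i,K_i')=\Phi_i$ and $\min(K_i,K_i')=f_i-N_i$. Moreover, $K_i>K_i'$ only where $d_i<2/j$, and $K_i<K_i'$ only where $d_i>1/j_0$. So (P3) applies in the $i$-th slot.

\textbf{Step 1: lifting the class.} Starting from $v_0=v$, we construct
\[
v_i\in\HF^W\langle\Phi_1,\dots,\Phi_i,f_{i+1},\dots,f_{2k}\rangle .
\]
Replacing $f_i$ by $f_i-N_i$ kills $v_{i-1}$, since $W$ has length $N\le N_i$. By exactness there is a class $v_i$ with two properties. It has the same image as $v_{i-1}$ when the $i$-th letter is replaced by $K_i$, and it has image zero when that letter is replaced by $K_i'$.

Put $u=v_{2k}\in\HF^W(H^{(2)})$. Let $\pi$ be continuation from $H^{(2)}$ to $\langle K_1,\dots,K_{2k}\rangle$. Then $\pi u$ is the image of $v$. This word dominates $H_{j',j'}(\bI)$ for some $j'$ independent of $m$. Hence $\iota_d\pi u\neq0$ for infinitely many $m$. Fix one such $m$.

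\textbf{Step 2: rotation moves it.} Let $\pi'$ be continuation from $H^{(2)}$ to the rotated word $\langle K_{1+k},\dots,K_{2k+k}\rangle$. Let $i\le2k$ be the last index with $I_i\ne I_{i+k}$. We have $K_{i+k}\le\Phi_i$ everywhere, and $K_{i+k}\le-j_0\le-N_i$ where $d_i\le2/j$. Thus $K_{i+k}\le K_i'$, and $\pi'$ factors through
\[
\langle\Phi_1,\dots,\Phi_{i-1},K_i',K_{i+1},\dots,K_{2k}\rangle .
\]
There $u$ has the same image as $v_i$, namely zero. So $\pi'u=0$, and $\pi Ru=0$ by (P5). It follows that $\iota_d(R-1)u\ne0$.

Apply Lemma \ref{spread} on $X_m$, with $p=2$ and $\epsilon=d/5$. The bound passes to $M$, because lifting preserves powers and does not increase distances.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{main} and \ref{cone}]
In case (L), apply Propositions \ref{essL} and \ref{split} to the word $\langle Ng^j_{A\cup P}(x),Ng^j_A(y)\rangle$, using neighbourhoods of size $\delta/3$. Then let $N\to\infty$.

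In case (H), choose four disjoint intervals $P_1^\pm,P_2^\pm\subset J$. On $\R/\Z$ consider the function
\[
h_j=\sum_{i=1,2}\big(g^j_{P_i^+}-g^j_{P_i^-}\big).
\]
For large $j$ it takes values in $[-1,1]$ and equals $\pm1$ on $P_i^\pm$. Let $a_N$ and $b_N$ be the time-one maps of $Nh_j(x)$ and $Nh_j(y)$. Their Hofer norms are at most $2N$, whatever $j$ is.

Let $w=b^{k_{2q}}a^{k_{2q-1}}\cdots b^{k_2}a^{k_1}\in\mathbb F_2$, with all $k_i\ne0$. The map $w(a_N,b_N)$ is generated by the word with letters $\Phi_i=k_iNh_j-|k_i|N$, evaluated alternately at $x$ and $y$. For $1\le i\le2q$ put $I_i=P_1^{\operatorname{sign}k_i}$ and $I_{i+2q}=P_2^{\operatorname{sign}k_i}$. By Proposition \ref{essH} this itinerary is essential, with some constant $C_w$. For $N>2C_w$ and $j\ge j(w,N)$, Proposition \ref{split} gives an $l$ with
\begin{equation}\label{estimate}
d_H\big(w(a_N,b_N),\Ham^{2^l}(M)\big)\ge(N-2C_w)/5 .
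\end{equation}
This proves Theorem \ref{main}.

Now choose $j=j(N)$ large enough for all such words of length at most $N$. The rule $w\mapsto(w(a_N,b_N))_N$ is a homomorphism to the cone. An element not conjugate to a power of $a$ or $b$ is conjugate to a word as above, so \eqref{estimate} gives the distance claim. Such elements are not in the kernel. The kernel is normal and contains neither $[a^k,b]$ nor $[a,b^k]$ for $k\neq0$. It is therefore trivial.
\end{proof}

\section{Crossing hypersurfaces}\label{hyp}

\subsection{A class carried by a hypersurface}
The next lemma implies that a homologically non-trivial level set is heavy. For the general relation between heaviness and relative symplectic cohomology, see \cite{MSV}.

\begin{lem}\label{heavy}
Let $X$ be closed, let $x$ be a smooth map from $X$ to a circle, and let $\xi\in H_{2n-1}(X)$ be the class of a regular level. For every interval $J$ there is a function $0\le\zeta\le1$ supported in $x^{-1}(J)$ with the following property. For each $N\ge2$ there is a class
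\[
\alpha=\xi+(\text{terms of negative action})\quad\text{with}\quad c(\alpha;-N\zeta)\le1-N .
\]
\end{lem}

\begin{proof}
Shrink $J$ so that it consists of regular values. Cover the circle by two arcs $I,I'$ such that $I'$ lies in the interior of $J$ and $I\cap I'$ consists of two disjoint intervals $P,P'$. Fix a large $j$, omit it from the notation, and put $\zeta=-g_I$. Property (P3) gives exact sequences
\begin{gather}
\HF^W(Ng_{P\cup P'})\xrightarrow{\partial}\HF^W(0)\to\HF^W(Ng_I)\oplus\HF^W(Ng_{I'}),\label{mv1}\\
\begin{split}
\HF^W(-N)\to\HF^W(Ng_{P\cup P'})&\to\HF^W(Ng_P)\oplus\HF^W(Ng_{P'})\\&\to\HF^W(-N).
\end{split}\label{mv2}
\end{gather}
Call $u\in\HF^W(Ng_{P\cup P'})$ \emph{split} if it maps to $(e,0)$ in \eqref{mv2}.

First replace each function $Ng$ by $\eta(g+\mu)$. Here $\mu$ is a small positive function making all of them Morse, and $\eta<1$ is as in (P4). Take the window $W_0=[-\eta/2,\eta/2)$. On the summand given by (P4), both sequences are Poincar\'e dual to the cohomological Mayer--Vietoris sequences of the preimages of the arcs. The class $1\in H^0(x^{-1}(P))$ is split, and its image under $\partial$ is $\pm\xi$. Continuing to depth $N$, we obtain a split class in the window $W_0$ with $\partial u=\pm\xi$.

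Any two split classes in $W_0$ differ by a class coming from $\HF^{W_0}(-N)$. This difference dies when $N$ is increased by $1$, while the term $\HF^{W_0}(0)$ of \eqref{mv1} does not change. So every split class in $W_0$ has $\partial u=\pm\xi$.

Finally take $W=[1-N,\eta/2)$. The unit vanishes in $\HF^W(-N)$, so a split class $u$ exists. Its image in the window $W_0$ is split, so $\alpha=\pm\partial u$ has the required form. By \eqref{mv1}, $\alpha$ vanishes in $\HF^W(-N\zeta)$. Now use (P2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{diam}]
As in \cite{Us}, we bound Hofer's norm using long-lived classes. Choose $x:M\to\R/\Z$ with $\xi\ne0$. Put $\nu=\dim H_*(M;\Q)$, take disjoint intervals $P_0,\dots,P_\nu$, and let $g=g^j_{P_0\cup\dots\cup P_\nu}$ for a fixed large $j$. Let $N>3$. Lemma \ref{heavy} with $J=P_i$ gives
\[
0=c(\alpha;0)\le c([M];N\zeta)+1-N .
\]
Since $Ng_{P_i}\ge N\zeta-N$, it follows that $e\ne0$ in $\HF^{[-2,N-2)}(Ng_{P_i})$.

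As in \eqref{mv2}, there is $u_i\in\HF^{[1-N,1)}(Ng)$ that maps to $e$ for $P_i$ and to $0$ for the other intervals. The module generated by the classes $\iota_{N-3}u_i$ surjects onto a sum of $\nu+1$ non-zero cyclic modules. So it cannot be generated by $\nu$ elements. If $d_H(\phi_{Ng},\mathrm{id})<N-3$, then by (P5) the map $\iota_{N-3}$ would factor through some $\HF^W(0)$, a subquotient of $\Lambda^\nu$. This is impossible. Hence $N-3\le d_H(\phi_{Ng},\mathrm{id})\le N$, and subadditivity gives $d_H(\phi_{tg},\mathrm{id})=|t|$ for all $t$.
\end{proof}

\subsection{Proof of Proposition \ref{essH}}
Let $\bI$ have $2q$ gates. Choose $r/2>r_1>\dots>r_q>r/4$ and put $B_i=[-r_i,r_i]$. For $1\le l\le q$ let
\[
\bJ_l=(J,B_1,\dots,J,B_l,\,Y,B_{l+1},\dots,Y,B_q).
\]
We show that $\bJ_1,\dots,\bJ_q$, and then $\bI$, are essential.

Two facts will be used repeatedly. First, for bounded $j$ and $N$, the projection of an orbit to $Y^2$ has length bounded independently of $m$. For large $m$ we may therefore regard $x$ and $y$ as real-valued along it. Second, over the square $|x|,|y|\le r$ the field $X_x$ increases $y$ and the field $X_y$ decreases $x$, both at speed at least $b_0$. Put $\lambda_0=2r/b_0$.

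\smallskip
\textbf{Step 1: $\bJ_1$ is essential.} Apply Lemma \ref{heavy} on $X_m$ to $x$ and to $y$, obtaining $\zeta,\alpha$ and $\zeta',\alpha'$. The leading term of $\alpha*\alpha'$ is, up to sign, the class of $\{x=y=0\}$. This class is non-zero: since the bracket has constant sign there, $\omega^{n-1}$ has non-zero integral over it. By (P2),
\[
0=c(\alpha*\alpha';0)\le c([X_m];\langle N\zeta,N\zeta'\rangle)+2-2N .
\]
In $H_{j,j}(\bJ_1)$, all letters after the first are functions of $y$. They can be merged without changing spectral invariants. For large $N$ the resulting two-letter word dominates $\langle N\zeta-N,N\zeta'-N\rangle$. Hence $c([X_m];H_{j,j}(\bJ_1))\ge-2$ for all $j$ and $m$. So the unit shows that $\bJ_1$ is essential, with constant $3$.

\smallskip
\textbf{Step 2: from $\bJ_l$ to $\bJ_{l+1}$.} In slot $2l+1$, cover $Y$ by the arcs $I^+=[-r/4,m/2+r/4]$ and $I^-=-I^+$. Their intersection is $J\cup(J+m/2)$. With the gate $J+m/2$ in this slot, no orbit is trapped for large $m$. By Lemma \ref{basic} that gate contributes zero, and we get an exact sequence
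\[
V^W(\bJ_{l+1})\xrightarrow{\partial}V^W(\bJ_l)\to V^W(I^+)\oplus V^W(I^-).
\]
By (E1), it suffices to show that a fixed shift kills the last two groups. The substitution $(x,y)\mapsto(-x,-y)$ exchanges them, so we consider $I^+$.

Let $E$ be the word whose only non-zero letter is in slot $2l$ and is a fixed $1$-periodic function of $y$ with derivative $\lambda_0$ on $[-r,r]$. Let $2/j<r_l-r_{l+1}$, and suppose that $H_{j,N}+E$ has a trapped orbit. Denote its conserved coordinates in slots $2l-1,\dots,2l+2$ by $x_1,y_1,x_2,y_2$. For large $m$,
\[
|x_1|<r/2,\qquad |y_1|<r,\qquad x_2>-r/2,\qquad y_2<r_l .
\]

The letter in slot $2l+1$ has non-negative derivative at $x_2$, and the derivative is zero unless $|x_2|<r$. In this slot the orbit therefore cannot cross the level $y=y_1$ downwards. So $y_1\le y_2<r_l$.

At such a value $y_1$ the function $g^j_{B_l}$ has non-negative derivative. Hence in slot $2l$ the orbit follows $\lambda X_y$ for unit time, with $\lambda\ge\lambda_0$. While $x\in[-r,r]$, it decreases at speed at least $2r$. It thus leaves this interval at $-r$ and cannot return. This gives $x_2\le-r$, a contradiction. Lemma \ref{basic}(2) completes the step.

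\smallskip
\textbf{Step 3: shrinking the gates.} By (E2), it remains to show that a fixed shift kills the kernel of $V^W(\bJ_q)\to V^W(\bI)$. Interpolate the endpoints linearly to obtain itineraries $\bI(\beta)$, with $\bI(0)=\bJ_q$ and $\bI(1)=\bI$. Fix a large $j$ and put $H(\beta,N)=H_{j,N}(\bI(\beta))$. Call the derivative of a letter in its coordinate its \emph{slope}. The $\beta$-derivative of a letter is bounded by the absolute value of its slope.

For bounded $N$ and large $m$, all slopes along a trapped orbit are at most $\lambda_0$ in absolute value. Indeed, in an $x$-slot with slope $\lambda$ we have $|x|<r$, and $y$ starts and ends in $(-r,r)$. It moves through $[-r,r]$ in one direction only, so it stays there throughout, and $b_0|\lambda|\le2r$. The $y$-slots are treated in the same way.

A trapped orbit thus satisfies $|\int\partial_\beta H|\le2q\lambda_0$ and $\int\partial_NH\le0$. Any other orbit satisfies $|\int\partial_\beta H|\le KN$ and $\int\partial_NH\le-1$, where $K=2qj\max\vartheta'$.

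For $\tau\in[0,1]$, concatenate the two paths
\[
s\mapsto H(\tau s,j),\qquad s\mapsto H\big(\tau(1-s),j\exp(Ks)\big),\qquad s\in[0,1].
\]
The first is non-increasing. Along the second, trapped orbits have drift at most $2q\lambda_0$, and the others have drift at most $KN-KN=0$. So Lemma \ref{slow}(1) applies to the concatenation with $\kappa=4q\lambda_0+1$, and gives a map independent of $\tau$.

For $\tau=1$ this map factors through continuation to $H_{j,j}(\bI)$. For $\tau=0$ it is continuation to $H_{j,j\exp K}(\bJ_q)$, followed by $\iota_\kappa$. A class in the kernel dies in $\HF^W(H_{j,j}(\bI))$ for some $j$ and all large $m$, so $\iota_\kappa$ kills it. Since $\kappa$ does not depend on $j$ or $W$, the proof is complete. \qed

\section{Pairs of Lagrangians}\label{lag}

In this section $M$ satisfies (L). Put $A'=[0,3\delta]$ and $A''=[2\delta,\infty)$. Proposition \ref{essL} follows from two lemmas about the unit.

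\begin{lem}\label{lives}
The unit is non-zero in $V^{[a,b)}(A,A,Y,A)$ whenever $a<0<b$.
\end{lem}

\begin{lem}\label{dies}
For small $\delta$ there is $C>0$ such that the unit vanishes in $V^{[-N,C)}(A,A,A',A)$ for every $N$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{essL}]
The itinerary $(A,Y,A'',Y)$ has no trapped orbits, since $x$ is conserved at all times. Its groups vanish by Lemma \ref{basic}(2), so the unit vanishes for $(A,A,A'',A)$. Apply Lemma \ref{basic}(1) to $A'\cup A''=Y$ in the third slot. By Lemma \ref{dies}, the unit of $(A,A,Y,A)$ equals $\partial v$ for some $v\in V^{[-N,C)}(A,A,P,A)$. By Lemma \ref{lives}, the image of $v$ in the window $[-C,N)$ is non-zero.
\end{proof}

\subsection{Proof of Lemma \ref{lives}}
In case (a) there are no non-constant holomorphic spheres, and no such discs with boundary on $L_1$ or $L_2$. In case (b) the same holds for a generic almost complex structure, for dimension reasons \cite{Se}. So the Floer homology of the pair $(L_1,L_2)$ is defined classically.

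Let $H=H_{j,j}(A,A,Y,A)$. Its first letter vanishes near $L_1$, and the others vanish near $L_2$. Hence the only chord of $sH$ from $L_1$ to $L_2$ is the constant one, which is non-degenerate and has action zero. Let $\ell(s)$ be the spectral number, for $sH$, of the generator of $\HF(L_1,L_2)$. It is continuous in $s$ and lies in a countable group of periods, so it is constant.

Hamiltonian Floer homology acts on $\HF(L_1,L_2)$. This action respects filtrations, and $[M]$ acts as the identity; compare \cite{KS}. Therefore $\ell(1)\le c([M];H)+\ell(0)$, that is, $c([M];H)\ge0$. Now use (P2). \qed

\subsection{Proof of Lemma \ref{dies}}
Choose a smooth non-increasing function $u$ that vanishes on $[0,4\delta]$, equals $-1$ on $[5\delta,\infty)$, and is concave where $u\ge-1/2$. Put
\[
U_s=\langle su(x),su(y),su(x),su(y)\rangle,\qquad s\ge0 .
\]
Each $U_s$ dominates $H_{j,j}(A,A,A',A)$ for large $j$.

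We shall find a Hamiltonian $E$, independent of $s$ and with $|E|\le C_0$, with the following property. For every $a$, the unit of the constant Hamiltonian $C_0$ maps to zero in $\HF^{[a,C_0+1)}(U_s+E)$ when $s$ is large. Continuation to $U_s-C_0$ then proves the lemma with $C=2C_0+1$.

Call an orbit of $U_s+E$ \emph{high} if $u\ge-1/2$ in all four slots. Every other orbit has drift at most $-1/2$ with respect to $s$. To apply Lemma \ref{slow}, we exclude the high orbits by their action in case (a), and by their degree in case (b).

\smallskip
\textbf{Case (a).} On a regular neighbourhood of $L_1\cup L_2$, the form $\omega$ has a primitive $\lambda$ that is exact on $L_1$ and $L_2$. By (a), every disc in $M$ with boundary in this neighbourhood has area $\oint\lambda$.

Let $\sigma,\tau$ be the time-$\epsilon$ maps of cut-off linear Hamiltonians in the Darboux chart. Near the origin, $\sigma$ translates $p_1$ by $\epsilon$ and $\tau$ translates $q_1$ by $\pm\epsilon$. For small $\epsilon$, consecutive members of the cyclic list
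\[
L_1,\quad L_2,\quad L_3=\sigma L_1,\quad L_4=\tau L_2
\]
meet at exactly one point. The four points are the corners of a square whose sides lie in these Lagrangians. Choose the sign so that $\oint\lambda=-\epsilon^2$ around the square.

Let $E$ be supported in the pauses, running $\sigma^{-1}$ and $\sigma$ before and after the third slot, and $\tau^{-1}$ and $\tau$ before and after the fourth. The orbits of $U_s+E$ correspond, with the same actions, to those of
\[
\langle su(x),su(y),su(x\circ\sigma^{-1}),su(y\circ\tau^{-1})\rangle .
\]

A high orbit of this word consists of four arcs. The $i$-th arc lies at a constant fibre norm $\xi_i<5\delta$ from $L_i$. The canonical form $\lambda_i$ of $T^*L_i$ has integral $s\xi_iu'(\xi_i)$ over it, and $\lambda-\lambda_i$ is exact near $L_i$. As $\delta\to0$, the endpoints of the arcs tend to the corners of the square, uniformly in $s$. So the action is
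\[
s\sum_{i=1}^4\big(u(\xi_i)-\xi_iu'(\xi_i)\big)+\epsilon^2+o(1).
\]
Each summand is non-negative by concavity. For small $\delta$, all high orbits therefore have action greater than $b=\epsilon^2/2$.

All orbits of $E=U_0+E$ have action zero. So the image of the unit in $\HF^{[a,C_0+1)}(E)$ comes from $\HF^{[a,b)}(E)$. By Lemma \ref{slow}(3), it dies for large $s$.

\smallskip
\textbf{Case (b).} We grade orbits so that critical points of small Hamiltonians have their Morse index. The unit then has degree $4$. Let $E=\langle v(x),v(y),v(x),v(y)\rangle$, where $v(\xi)=-2\xi^2$ for $\xi\le5\delta$ and $v$ is constant for $\xi\ge6\delta$. By Lemma \ref{slow}(4), it suffices to show that small non-degenerate perturbations of high orbits have degree at least $6$.

On a high orbit, $f=su+v$ satisfies $f''\le-4$ and $f'/\xi\le-4$. Each arc is a reparametrized geodesic. Trivialize $TM$ along it using the horizontal and vertical splitting and parallel transport. In an $x$-slot the linearized flow is then generated by the Jacobi form
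\[
\tfrac12\Big(f''p_\parallel^2+\frac{f'}{\xi}p_\perp^2+\xi f'\mathcal K q_\perp^2\Big)\le-2|p|^2,
\]
where $\mathcal K\ge0$ is the curvature. In a $y$-slot the corresponding form is at most $-2|q|^2$.

The frames match in the flat chart, and close up after a simultaneous rotation of $q$ and $p$. The $q$-planes form a Lagrangian subbundle over the whole plumbing, which is simply connected. So this trivialization computes the degree.

Decreasing a quadratic Hamiltonian cannot decrease the degree. We therefore compare with the path generated by $-\frac c2|p|^2$ and then $-\frac c2|q|^2$, repeated twice, for $c=4$. In each plane $(q_i,p_i)$, one pair of these shears has trace $2-c^2$. It is non-degenerate for all $c>0$, and has degree $2$ because for small $c$ it is a maximum. For $c=4$ it is hyperbolic, so its second iterate has degree $1+2(2-1)=3$. The two planes give $6$ in total. The closing rotation commutes with the shears and preserves hyperbolicity, so it does not change the degree. This proves the bound. \qed

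\section{Roots of a fixed order}\label{roots}

We now prove Theorem \ref{fixedk}. Since $\Ham^k\subset\Ham^p$ when $p$ divides $k$, we may take $k=p$ prime. By Lemmas \ref{spread} and \ref{descend}, it suffices to find Hamiltonians with $\iota_d(R-1)\ne0$ for arbitrarily large $d$, while $\nu$ stays bounded.

To bound $\nu$, we follow \cite{PS,Wa} and work in a non-trivial free homotopy class. Properties (P1) and (P5), and hence Lemma \ref{spread}, hold in such a class. We also enlarge $\Gamma$ to $\R$. The Floer complex of action at most zero is then a free $\Lambda_0$-module on the orbits, and trajectories are weighted by $T^{\text{energy}}$, with topological energy in the case of continuation maps.

Assume first that (F) holds with $\chi(Z)\ne0$.

\subsection{Periodic orbits in one class}
Identify a neighbourhood $U$ of $a\cup b$ with the cross $\{|x|<r\}\cup\{|y|<r\}$ in $\R^2/\Z^2$, so that $a=\{x=0\}$ and $b=\{y=0\}$. We may assume that $\{x,y\}\ge b_0>0$ over $U$. The fields $X_x$ and $X_y$ are horizontal for the symplectic connection. We orient $a$ and $b$ along them.

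Choose a prime $\ell$ not dividing $\chi(Z)$. Choose $m\ge1$ so that the monodromies of $a^m$ and $b^m$ act trivially on $H_*(Z;\Z/\ell)$, and put
\[
\gamma=a^{2m}b^m(a^mb^m)^{p-1}.
\]
The Lefschetz number $L(\gamma)$ of the monodromy of $\gamma$ is congruent to $\chi(Z)$ modulo $\ell$. So it is non-zero.

Put $\lambda_1=(2m+1)/b_0$. Choose $f$ supported in $(-r/2,r/2)$ such that $\{0<f'<\lambda_1\}$ consists of two intervals $E_-<E_+$, with $f'>\lambda_1$ between their closures. Choose a bump function $0\le\zeta\le1$ that equals $0$ near $\overline{E}_-$ and $1$ near $\overline{E}_+$, increases only between these intervals, and decreases only where $f'<0$. Set
\[
f_s=f+s(\zeta-1),\qquad H_s=\langle f_s(x),f_s(y)\rangle+P,\qquad s\ge0 .
\]
The letters are extended by constants. The term $P$ is a small perturbation, independent of $s$ and supported in a pause and over $U$.

The group $\pi_1(\Sigma)$ retracts onto $\pi_1(U)=\langle a,b\rangle$, by folding a second handle onto the first. So loops in $U$ that are freely homotopic in $\Sigma$ are freely homotopic in $U$. Consider an orbit of $H_s^{(p)}$ whose projection is freely homotopic to $\gamma$. The word $\gamma$ is cyclically reduced, with $2p$ syllables. So each of the $2p$ slots contributes one syllable, in one of $p$ distinct cyclic arrangements.

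It follows that every slope along the orbit lies in $(0,\lambda_1)$, so every conserved coordinate lies in $E_-\cup E_+$. There $f_s-f$ is locally constant. Hence these orbits do not depend on $s$, and for generic $P$ they are non-degenerate for all $s$. Rotation permutes them freely. Let $n(z)$ be the number of slots in which the coordinate of the orbit $z$ lies in $E_-$. Call $z$ a \emph{top} orbit if $n(z)=0$.

\begin{lem}\label{index}
The signed count of top orbits is $\pm pL(\gamma)$.
\end{lem}

\begin{proof}
Fix one cyclic arrangement. The fixed point index is stable under small perturbations, so we may set $P=0$. Trivialize the fibration smoothly over the central square.

A choice of coordinates $x_i,y_i\in E_+$, $1\le i\le p$, determines a polygonal loop in $U$ with the given syllables. Parallel transport along it is a map $\mu_{x,y}:Z\to Z$ isotopic to the monodromy. Given also $z\in Z$, let $\tau_i,\tau_i'\in(0,\lambda_1)$ be the times that $X_x$ and $X_y$ need to traverse the sides of the horizontal lift through $z$. The top orbits are the solutions of
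\[
f'(x_i)=\tau_i,\qquad f'(y_i)=\tau_i',\qquad\mu_{x,y}(z)=z .
\]
Up to an overall sign, their total index is the degree of this system. On $E_+$ the function $f'$ runs from $\lambda_1$ to $0$. We can therefore deform the times to constants, and $\mu_{x,y}$ to a fixed map, without creating solutions on the boundary. The degree is thus $\pm L(\gamma)$. Rotation preserves indices, so all $p$ arrangements contribute equally.
\end{proof}

Fix a free homotopy class in $M$, lying over $\gamma$, in which the signed count of top orbits is non-zero. Let $\nu$ be the number of all orbits in this class. Let $C_s\cong\Lambda_0^\nu$ be the corresponding $\Z/2$-graded Floer complex of $H_s^{(p)}$.

\subsection{Proof of Theorem \ref{fixedk}}
Fix a large $s$, and consider parameters in $[0,2s]$. By Gromov compactness there is $\hbar>0$ such that the following statements hold modulo $T^\hbar$, because only stationary trajectories contribute.
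\begin{itemize}
\item The chain map inducing $R$ is a fixed signed permutation of the orbits, of order $p$.
\item For small $h$, the continuation map $C_{s'}\to C_{s'+h}$ is $z\mapsto T^{n(z)h}z$.
\end{itemize}

Let $\Pi=1-\frac1p\sum_{i=0}^{p-1}R^i$, regarded as a chain map. By a \emph{step} we mean $\Pi$ followed by continuation over a short interval of length $h<\hbar$. Modulo $T^h$, every step is the same rational projector $\Pi_0$. Its image is the sum of the non-trivial representations of $\Z/p$ in the span of the top orbits. Denote its rank by $\rho\le\nu$. Since rotation acts freely, the Euler characteristic of $\operatorname{im}\Pi_0$ is $(p-1)/p$ times the signed count of top orbits in our class. So it is non-zero.

Compose steps to obtain chain maps $\Psi:C_0\to C_s$ and $\Psi':C_s\to C_{2s}$. The $(\rho+1)$-st exterior power of a step is divisible by $T^h$. Hence those of $\Psi$ and $\Psi'$ are divisible by $T^s$. Both maps reduce to $\Pi_0$ modulo the maximal ideal. By the Smith normal form, their images modulo $T^s$ are subcomplexes
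\[
G\subset C_s/T^s,\qquad G'\subset C_{2s}/T^s
\]
that are free direct summands, as modules, and reduce to $\operatorname{im}\Pi_0$. The map $\Psi':G\to G'$ is an isomorphism modulo the maximal ideal, and hence an isomorphism.

Give $\Lambda_0/T^a$ the length $a$. This length is additive on finitely presented torsion modules. Since $G$ has non-zero Euler characteristic, its homology has length at least $s$. That homology is a sum of at most $\nu$ cyclic modules. So it contains a class $v$ with $T^{s/\nu-1}v\ne0$.

The map $\Psi':C_s/T^s\to G'$ sends $T^{s/\nu-1}v$ to a non-zero class, and its first factor is $\Pi$. On homology, $\Pi$ is a multiple of $R-1$. Therefore $T^{s/\nu-1}(R-1)\ne0$ on $H(C_s/T^s)$, which is the Floer homology of the interval $(-s,0]$. Passing to the window $[1-s,1)$, we obtain
\[
\iota_d(R-1)\neq0,\qquad d=s/\nu-3 .
\]
Fix $l$ with $p^l>\nu$. Lemma \ref{spread} with $\epsilon=0$ shows that $d_H(\phi_{H_s},\Ham^{p^l}(M))\to\infty$ as $s\to\infty$. Lemma \ref{descend} now gives $\pow_p(M)=\infty$.

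Finally, let $M=\Sigma\times N$. Carry out the construction on $\Sigma$, where $Z$ is a point, and pull $H_s$ back to $M$. Use the free homotopy class that is trivial in $N$. By the K\"unneth formula, as in \cite{Zh,PSS}, the filtered groups are those of $\Sigma$ tensored with $H_*(N;\Q)$, compatibly with $R$ and $\iota_d$. Thus $d$ is unchanged, and $\nu$ is multiplied by $\dim H_*(N;\Q)$. The same two lemmas apply. \qed

\end{document}
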